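\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumitem}
    \setlist[enumerate]{label=(\roman*)}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\from}{\colon}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\ab}{ab}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Orbits of substitutions and the $2n$-conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

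\begin{abstract}
    We prove the $2n$-conjecture for D0L systems: if two substitutions $g$ and $h$ over an $n$-letter alphabet satisfy $g^t(w)=h^t(w)$ for $0\leq t<2n$, then they do so for every $t$. It follows that equality of D0L sequences can be decided in polynomial time, even when the alphabet is part of the input. Both statements come from a theorem about endomorphisms of free groups. Its bound depends on the stable rank and the incidence matrix of $g$, and it is attained in every rank. The proof places a tail of the orbit of $w$ inside an invariant subgroup of rank at most $n$, on which comparing $g$ with $h$ reduces to linear algebra modulo a prime.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

In the 1970s, work on Lindenmayer systems brought up a basic question about iterated substitutions. Let $A$ be an alphabet with $n$ letters, $g$ an endomorphism of the free monoid $A^*$ and $w$ a word. The sequence $w,g(w),g^2(w),\dots$ is called a \emph{D0L sequence}, and the question is how to recognize when two such sequences are equal. Culik and Fri\v{s} proved that this is decidable \cite{Culik1977}. Ehrenfeucht and Rozenberg found a second proof, and then an explicit number of initial terms that it is enough to compare \cite{Ehrenfeucht1978,Ehrenfeucht1980}. That number is very large, and it depends on the lengths of the words involved. The \emph{$2n$-conjecture}, recorded by Salomaa in 1978, predicts that the first $2n$ terms always suffice \cite{Salomaa1978} (see also \cite{Rozenberg1980}).

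Karhum\"aki proved the conjecture for $n=2$ \cite{Karhumaki1981}, and classical examples show that about $3n/2$ terms may be needed. Honkala improved the general bound and found polynomial bounds for special classes of systems \cite{Honkala2001,Honkala2007}. Ruohonen obtained an enormous bound depending only on $n$ \cite{Ruohonen2005}, as well as an algorithm which runs in polynomial time for each fixed alphabet \cite{Ruohonen2008}. As far as we know, the conjecture has remained open for every $n\geq 3$, and no bound polynomial in $n$ was available for arbitrary systems. The purpose of this paper is to prove the conjecture in full (Theorem~\ref{t:2n}). As a consequence, equality of D0L sequences is decidable in polynomial time with no restriction on the alphabet (Corollary~\ref{c:ptime}).

Our approach adapts an idea from Goulet-Ouellet's study of the pronilpotent quotients associated with substitutions \cite{GouletOuellet2022}. There, one passes to the stable part of a free group endomorphism, and what finite $p$-groups detect about this part is read from an incidence matrix modulo $p$. For a substitution, the matrix to be used is that of a return substitution, which acts on a different free group. We follow the same plan. The incidence matrices of $g$ and $h$ themselves can only compare numbers of letters. However, a tail of the orbit of $w$ lies in a $g$-invariant subgroup $B$ of rank at most $n$ for which the matrix of $g|_B$ modulo $p$ does control equality of words. Roughly speaking, $n$ terms are spent in reaching the rank of $B$, and $n$ more in filling the vector space $B/B^p[B,B]$.

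The subgroup $B$ is built from overgroups of least possible rank, which are discussed in \S\ref{s:hulls}. Two deep results are used there: Jaikin-Zapirain's characterization of compressed subgroups \cite{Jaikin2024} and the theorem of Bestvina and Handel on fixed subgroups \cite{Bestvina1992}. In \S\ref{s:orbits}, we construct $B$ and prove our main result on free groups (Theorem~\ref{t:main}). We specialize it to free monoids in \S\ref{s:d0l}, and we close with examples showing that its bound is attained (\S\ref{ss:examples}).

\section{Hulls in free groups}
\label{s:hulls}

In this section, we attach to every finite subset of a free group a subgroup, called its hull. The results quoted from the literature are stated in \S\ref{ss:compressed}, and hulls are defined in \S\ref{ss:envelopes}. In \S\ref{ss:rigidity}, we give a condition under which two homomorphisms that agree on a set also agree on its hull.

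\subsection{Compressed subgroups}
\label{ss:compressed}

Throughout the paper, $F$ is a free group with a finite basis $A$, and $\rk K$ is the rank of a subgroup $K$. Following Dicks and Ventura \cite{Dicks1996}, a finitely generated subgroup $K\leq F$ is called
\begin{itemize}
    \item \emph{compressed} if $\rk K\leq\rk K'$ whenever $K\leq K'\leq F$;
    \item \emph{inert} if $\rk(K\cap K')\leq\rk K'$ for every finitely generated $K'\leq F$.
\end{itemize}

The group ring $\qq F$ embeds in Linnell's division ring $D_F$ \cite{Linnell1993}. The \emph{Fox derivative} is the unique map $\partial\from F\to D_F^A$ which sends the letters to the standard basis vectors and satisfies $\partial(uv)=\partial(u)+u\,\partial(v)$. For $X\subseteq F$, let $W_F(X)$ be the left $D_F$-subspace spanned by $\partial(X)$. The product rule gives $W_F(X)=W_F(\langle X\rangle)$. Therefore
\begin{equation}\label{eq:dim}
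    \dim W_F(K)\leq\rk K\quad\text{for all } K\leq F,\qquad \dim W_F(F)=\rk F.
\end{equation}

\begin{theorem}[Jaikin-Zapirain \cite{Jaikin2024}]\label{t:jaikin}
    For a finitely generated subgroup $K\leq F$, the following are equivalent.
    \begin{enumerate}
        \item $K$ is compressed.
        \item $K$ is inert.
        \item $\dim W_F(K)=\rk K$.
    \end{enumerate}
\end{theorem}

The third condition is known as \emph{$L^2$-independence}, a notion introduced in \cite{Antolin2022}. It is usually expressed as the injectivity of the map $D_F\otimes_{\qq K}I_K\to D_F\otimes_{\qq F}I_F$ induced by the inclusion of augmentation ideals. The two formulations agree, because the rows of the matrix of this map are the derivatives of a basis of $K$.

We also need the two theorems below, as well as the Hopf property: a surjective homomorphism between free groups of the same finite rank is an isomorphism.

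\begin{theorem}[Bestvina--Handel \cite{Bestvina1992}]\label{t:bh}
    If $\alpha$ is an automorphism of a free group $H$ of finite rank, then its fixed subgroup satisfies $\rk\fix(\alpha)\leq\rk H$.
\end{theorem}

\begin{theorem}[Takahasi \cite{Takahasi1951}]\label{t:takahasi}
    Let $H\leq F$ be finitely generated. There are finitely many subgroups $K_1,\dots,K_l$ containing $H$ such that every subgroup of $F$ containing $H$ has some $K_i$ as a free factor.
\end{theorem}

\subsection{Envelopes}
\label{ss:envelopes}

The three lemmas of this subsection are direct consequences of Theorem~\ref{t:jaikin}, and statements of the same kind are found in \cite{Jaikin2024}. We prove them in the form in which they will be used.

\begin{definition}
    Let $X$ be a finite subset of $F$. We write $\rho_F(X)$, or simply $\rho(X)$, for the least rank of a subgroup of $F$ containing $X$. A subgroup of rank $\rho(X)$ which contains $X$ is called an \emph{envelope} of $X$.
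\end{definition}

Envelopes are compressed, since every overgroup of an envelope contains $X$.

\begin{lemma}\label{l:hull}
    A finite set $X\subseteq F$ has finitely many envelopes, one of which is contained in all the others. This smallest envelope is contained in every compressed subgroup which contains $X$.
\end{lemma}

\begin{proof}
    Apply Theorem~\ref{t:takahasi} to $\langle X\rangle$. An envelope has some $K_i$ as a free factor, and it equals $K_i$ because its rank is minimal. Hence there are finitely many envelopes.

    Let $K$ be an envelope and $K'$ be a compressed subgroup containing $X$. By Theorem~\ref{t:jaikin}, $K'$ is inert, so $\rk(K\cap K')\leq\rk K$. Thus $K\cap K'$ is an envelope. Letting $K'$ run over the envelopes, we find that their intersection is an envelope. Taking this intersection for $K$ gives the last assertion.
\end{proof}

We call the smallest envelope the \emph{hull} of $X$ and denote it by $\hull(X)$. The lemma has two consequences that we use repeatedly:
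\begin{gather}
    \hull(X)\leq\hull(Y)\quad\text{if } X\subseteq Y,\label{eq:monotone}\\
    \rho_K(X)=\rho_F(X)\quad\text{if } X\subseteq K \text{ and $K$ is compressed in $F$}.\label{eq:relative}
\end{gather}

\begin{lemma}\label{l:formula}
    For every finite set $X\subseteq F$, we have $\rho_F(X)=\dim W_F(X)$.
\end{lemma}

\begin{proof}
    The inequality $\dim W_F(X)\leq\rho_F(X)$ follows from \eqref{eq:dim}. We prove the opposite one by induction, the empty set being a trivial case. Write $X=Y\cup\{x\}$ with $x\notin Y$, and let $K$ be an envelope of $Y$. By induction, $d=\rk K$ is the dimension of $W_F(Y)$, so $W_F(K)=W_F(Y)$ by \eqref{eq:dim}. The subgroup $K'=\langle K,x\rangle$ contains $X$, has rank at most $d+1$, and satisfies $W_F(K')=W_F(X)$.

    If $\rk K'=\dim W_F(X)$, we are done. Otherwise $\rk K'=d+1$ and $\dim W_F(K')=d$. By Theorem~\ref{t:jaikin}, $K'$ is then not compressed, so it lies in a subgroup of rank at most $d$. Hence $\rho_F(X)\leq d=\dim W_F(X)$.
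\end{proof}

\begin{lemma}\label{l:join}
    If $K$ and $K'$ are envelopes of a finite set $X\subseteq F$, then so is $\langle K,K'\rangle$.
\end{lemma}

\begin{proof}
    Let $m=\rho_F(X)$ and $G=\langle K,K'\rangle$, a free group of finite rank. Every subgroup of $G$ is a subgroup of $F$, so $\rho_G(X)\geq m$. By Lemma~\ref{l:formula} applied in $G$, the space $W_G(X)$ has dimension at least $m$. It is contained in both $W_G(K)$ and $W_G(K')$, which have dimension at most $m$. These three spaces are therefore equal. It follows that $W_G(G)=W_G(K)+W_G(K')$ has dimension $m$, which means that $\rk G=m$.
\end{proof}

\subsection{Homomorphisms and hulls}
\label{ss:rigidity}

A homomorphism never increases $\rho$. When it does not decrease it either, it respects hulls.

\begin{lemma}\label{l:image}
    Let $g$ be an endomorphism of $F$ and $X\subseteq F$ be finite. Then $\rho(g(X))\leq\rho(X)$. If equality holds, then $g$ maps $\hull(X)$ isomorphically onto $\hull(g(X))$.
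\end{lemma}

\begin{proof}
    Let $H=\hull(X)$. Since $g(H)$ contains $g(X)$, we have
    \begin{equation*}
        \rho(g(X))\leq\rk g(H)\leq\rk H=\rho(X).
    \end{equation*}
    Suppose that equality holds throughout. Then $g|_H$ is injective by the Hopf property, and $g(H)$ is an envelope of $g(X)$, so it contains $\hull(g(X))$. The preimage of $\hull(g(X))$ under $g|_H$ is a subgroup of $H$ of rank $\rho(X)$ containing $X$. As $H$ is the smallest envelope of $X$, this preimage is $H$.
\end{proof}

The next proposition is the main result of the section. The idea of reducing an equalizer to a fixed subgroup when the images are inert also appears in work of Logan \cite{Logan2022}.

\begin{proposition}\label{p:rigid}
    Let $g$ and $h$ be endomorphisms of $F$ which agree on a finite set $X$. If $\rho(g(X))=\rho(X)$, then $g$ and $h$ agree on $\hull(X)$.
\end{proposition}

\begin{proof}
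    Let $H=\hull(X)$. Since $h(X)=g(X)$, Lemma~\ref{l:image} shows that $g$ and $h$ both map $H$ isomorphically onto $\hull(g(X))$. Thus $\alpha=(g|_H)^{-1}\circ h|_H$ is an automorphism of $H$, and it fixes every element of $X$. By Theorem~\ref{t:bh}, $\rk\fix(\alpha)\leq\rk H=\rho(X)$. So $\fix(\alpha)$ is an envelope of $X$ contained in $H$, and it must equal $H$.
\end{proof}

\section{Orbits of endomorphisms}
\label{s:orbits}

We now fix an endomorphism $g$ of $F$, and we let $n=\rk F$. We first isolate a subgroup on which $g$ preserves $\rho$ (\S\ref{ss:stable}). Inside it, we follow the hulls of the initial segments of an orbit (\S\ref{ss:orbit}) and measure their growth modulo a prime (\S\ref{ss:modp}). The main theorem is deduced in \S\ref{ss:main}.

\subsection{The stable part}
\label{ss:stable}

By Lemma~\ref{l:image}, the sequence $n_t=\rho(g^t(A))$ is non-increasing, and it starts at $n_0=n$. We call its eventual value the \emph{stable rank} of $g$, and we denote it by $r$. The next result plays the role that the Fitting decomposition of the incidence matrix plays in \cite{GouletOuellet2022}. In spirit, it is also close to the simplification of morphisms in \cite{Ehrenfeucht1978}.

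\begin{proposition}\label{p:stable}
    There are an integer $k$ with $0\leq k\leq n-r$ and a subgroup $S\leq F$ of rank $r$ such that:
    \begin{enumerate}
        \item\label{i:contains} $g^k(F)\leq S$ and $g(S)\leq S$;
        \item\label{i:preserves} $\rho(g(X))=\rho(X)$ for every finite set $X\subseteq S$.
    \end{enumerate}
\end{proposition}

\begin{proof}
    Let $k$ be the least index with $n_{k+1}=n_k$, so that $k\leq n-n_k$, and let $S=\hull(g^k(A))$. This subgroup contains $g^k(F)$, hence $g^{k+1}(A)$. Being compressed, it contains $\hull(g^{k+1}(A))$ by Lemma~\ref{l:hull}. By Lemma~\ref{l:image}, $g$ maps $S$ isomorphically onto this last hull. This proves \ref{i:contains} and shows that $g(S)$ is compressed. For a finite set $X\subseteq S$, two applications of \eqref{eq:relative} now give
    \begin{equation*}
        \rho_F(g(X))=\rho_{g(S)}(g(X))=\rho_S(X)=\rho_F(X),
    \end{equation*}
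    which is \ref{i:preserves}. Finally, $g^t(A)\subseteq S$ for all $t\geq k$, so \ref{i:preserves} implies $n_t=n_k$ for all $t\geq k$. Thus $\rk S=n_k=r$.
\end{proof}

\subsection{Hulls along an orbit}
\label{ss:orbit}

Let $S$ be as above and fix an element $v\in S$ with $v\neq 1$. For $t\geq 0$, put
\begin{equation*}
    X_t=\{v,g(v),\dots,g^t(v)\},\qquad H_t=\hull(X_t).
\end{equation*}
The whole orbit may generate a subgroup of infinite rank. The hulls are much better behaved.

\begin{proposition}\label{p:orbit}
    There are an integer $m$ with $1\leq m\leq r$ and a subgroup $B\leq F$ of rank $m$ such that:
    \begin{enumerate}
        \item\label{i:shift} $H_t$ and $g(H_t)$ are contained in $H_{t+1}$ for all $t\geq 0$;
        \item\label{i:rec} $H_{t+1}=\langle H_t,g(H_t)\rangle$ for all $t\geq m$;
        \item\label{i:limit} $H_t=B$ for all sufficiently large $t$.
    \end{enumerate}
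    In particular, $B$ contains every $H_t$, and $g(B)\leq B$.
\end{proposition}

\begin{proof}
    Since $X_t\subseteq S$, Proposition~\ref{p:stable} and Lemma~\ref{l:image} show that $g$ maps $H_t$ isomorphically onto $\hull(g(X_t))$. Both $X_t$ and $g(X_t)$ are subsets of $X_{t+1}$, so \ref{i:shift} follows from \eqref{eq:monotone}.

    Let $\rho_t=\rho(X_t)$. We have $\rho_0=1$, $\rho_t\leq\rho_{t+1}\leq\rho_t+1$ and $\rho_t\leq\rk S=r$. Let $m\geq 1$ be the least index with $\rho_m=\rho_{m-1}$. Then $\rho_{m-1}=\rho_m=m\leq r$. The set $Y=g(X_{m-1})$ satisfies $\rho(Y)=m$ by Proposition~\ref{p:stable}.

    Suppose that $t\geq m$ and $\rho_t=m$. The subgroups $H_t$ and $g(H_t)$ have rank $m$. Both contain $Y$, because $Y\subseteq X_t\cap g(X_t)$. So they are envelopes of $Y$, and $G=\langle H_t,g(H_t)\rangle$ has rank $m$ by Lemma~\ref{l:join}. As $G$ contains $X_{t+1}$, we get $\rho_{t+1}=m$, and $G$ is an envelope of $X_{t+1}$. Hence $H_{t+1}\leq G$, while $G\leq H_{t+1}$ by \ref{i:shift}. By induction, \ref{i:rec} holds and $\rho_t=m$ for all $t\geq m-1$.

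    The subgroups $H_t$ with $t\geq m-1$ thus form an increasing chain of envelopes of $X_{m-1}$. There are only finitely many such envelopes by Lemma~\ref{l:hull}, which proves \ref{i:limit}.
\end{proof}

\subsection{Reduction modulo a prime}
\label{ss:modp}

We have no bound for the time at which the chain $(H_t)$ reaches $B$. What we can bound is the time at which finite $p$-groups stop seeing the difference, and this is enough in view of the following standard fact.

\begin{lemma}\label{l:frattini}
    Let $p$ be a prime, $B$ be a group, and $H$ be a subgroup of $B$ which maps onto $B/B^p[B,B]$. If two homomorphisms $f,f'\from B\to F$ agree on $H$, then $f=f'$.
\end{lemma}

\begin{proof}
    Let $\pi$ be a homomorphism from $F$ to a finite $p$-group $P$, and let $Q$ be the image of $(\pi f,\pi f')\from B\to P\times P$. The image of $H$ generates the finite $p$-group $Q$ modulo its Frattini subgroup $Q^p[Q,Q]$, so it equals $Q$. This image lies in the diagonal, hence $\pi f=\pi f'$. Free groups are residually finite $p$-groups (see \cite{Ribes2010}), so $f=f'$.
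\end{proof}

For $u\in F$, let $\ab(u)\in\zz^A$ be the vector of exponent sums of $u$. The \emph{incidence matrix} $M_g$ is determined by $\ab(g(u))=M_g\ab(u)$. We keep the notation of \S\ref{ss:orbit}.

\begin{proposition}\label{p:dense}
    Let $d$ be the dimension of the rational span of the vectors $M_g^t\ab(v)$, $t\geq 0$. Then $d\leq m$, and for all but finitely many primes $p$, the subgroup $H_{2m-1-d}$ maps onto $B/B^p[B,B]$.
\end{proposition}

\begin{proof}
    The vectors $M_g^t\ab(v)$ have a non-zero minor of order $d$. Let $p$ be a prime which does not divide it (any prime if $d=0$). The group $V=B/B^p[B,B]$ is an $m$-dimensional vector space over $\ff_p$. Let $M$ be the linear map that $g|_B$ induces on $V$, and let $L_t$ be the image of $H_t$ in $V$. Proposition~\ref{p:orbit} gives
    \begin{equation*}
        L_t+ML_t\subseteq L_{t+1}\quad(t\geq 0),\qquad L_t+ML_t=L_{t+1}\quad(t\geq m),
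    \end{equation*}
    and $L_t=V$ for all large $t$.

    We first check that $\dim L_{m-1}\geq d$. Let $\bar v$ be the class of $v$ in $V$. The space $L_{m-1}$ contains $\bar v,M\bar v,\dots,M^{m-1}\bar v$, so it contains every $M^t\bar v$ by the Cayley--Hamilton theorem. The inclusion $B\leq F$ induces a linear map $V\to\ff_p^A$, which sends $M^t\bar v$ to the reduction of $M_g^t\ab(v)$. These reductions span a space of dimension $d$ by the choice of $p$. Hence $d\leq\dim L_{m-1}\leq m$.

    Next, suppose that $L_t=L_{t+1}$ for some $t\geq m-1$. Then $ML_{t+1}=ML_t\subseteq L_{t+1}$. Since $t+1\geq m$, it follows that $L_{t+2}=L_{t+1}$. The chain is thus constant from $t$ onward, and so $L_t=V$. In other words, starting from the index $m-1$, the dimension of $L_t$ increases at every step until it reaches $m$. This takes at most $m-d$ steps, whence $L_{2m-1-d}=V$.
\end{proof}

\subsection{Comparing two orbits}
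\label{ss:main}

We can now prove our main result on free groups. No assumption is made on $g$ or $h$, and the bound does not involve $h$.

\begin{theorem}\label{t:main}
    Let $g$ and $h$ be endomorphisms of a free group $F$ of finite rank $n$, and let $w\in F$. Let $r\leq n$ be the stable rank of $g$, and let $s$ be the dimension of the rational span of the vectors $M_g^t\ab(w)$, $t\geq n$. If
    \begin{equation*}
        g^t(w)=h^t(w)\quad\text{for } 0\leq t\leq n+r-s,
    \end{equation*}
    then $g^t(w)=h^t(w)$ for all $t\geq 0$.
\end{theorem}

\begin{proof}
    Write $N=n+r-s$ and $w_t=g^t(w)$. For $t<N$, the hypothesis gives $h(w_t)=h^{t+1}(w)=g(w_t)$. It is enough to prove that $h(w_t)=g(w_t)$ for all $t$, since the conclusion then follows by induction. Let $k$ and $S$ be given by Proposition~\ref{p:stable}, and let $v=w_k\in S$.

    Suppose first that $v=1$. Then $w_t=1$ for all $t\geq k$, so $s=0$ and $k\leq N$. Thus $g$ and $h$ agree on every $w_t$.

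    Suppose now that $v\neq 1$, and let $X_t$, $H_t$, $m$, $B$ and $d$ be as in \S\S\ref{ss:orbit} and~\ref{ss:modp}. We have $d\geq s$, because $k\leq n$. The integer $T=2m-1-d$ is non-negative, and
    \begin{equation*}
        k+T\leq (n-r)+(2r-1-s)=N-1.
    \end{equation*}
    So $g$ and $h$ agree on $w_0,\dots,w_{k+T}$, and in particular on $X_T$. Since $X_T\subseteq S$, we have $\rho(g(X_T))=\rho(X_T)$. By Proposition~\ref{p:rigid}, $g$ and $h$ agree on $H_T$. By Proposition~\ref{p:dense} and Lemma~\ref{l:frattini}, they agree on $B$. But $B$ contains $w_t$ for every $t\geq k$, which completes the proof.
\end{proof}

\section{D0L sequences}
\label{s:d0l}

We return to free monoids. The conjecture is proved in \S\ref{ss:2n}, its algorithmic consequence is given in \S\ref{ss:ptime}, and sharpness is discussed in \S\ref{ss:examples}. By a \emph{substitution} we mean an arbitrary endomorphism of $A^*$. It may erase letters, and it need not be injective or primitive.

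\subsection{The \texorpdfstring{$2n$}{2n}-conjecture}
\label{ss:2n}

The monoid $A^*$ embeds in the free group over $A$, and substitutions extend to endomorphisms of that group. Theorem~\ref{t:main} therefore applies, and positivity saves one term.

\begin{theorem}\label{t:2n}
    Let $g$ and $h$ be substitutions over an alphabet $A$ with $n\geq 1$ letters, and let $w\in A^*$. If $g^t(w)=h^t(w)$ for $0\leq t\leq 2n-1$, then $g^t(w)=h^t(w)$ for all $t\geq 0$.
\end{theorem}

\begin{proof}
    Since $n\leq 2n-1$, we have $g^n(w)=h^n(w)$. If this word is empty, then so are all later terms of both sequences, and there is nothing more to prove. Otherwise $M_g^n\ab(w)\neq 0$, because the entries of this vector add up to the length of $g^n(w)$. Thus $s\geq 1$ in Theorem~\ref{t:main}, and $n+r-s\leq 2n-1$.
\end{proof}

\subsection{Complexity}
\label{ss:ptime}

The words to be compared can be exponentially long, but they have short descriptions. A \emph{straight-line program} is an acyclic context-free grammar with one rule per variable, so it generates a single word. Plandowski showed that one can decide in polynomial time whether two such programs generate the same word \cite{Plandowski1994}. Lohrey showed that one can decide in polynomial time whether such a program represents the identity of the free group of rank~2 \cite{Lohrey2006}.

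\begin{corollary}\label{c:ptime}
    Given a finite alphabet $A$, two substitutions $g$ and $h$ over $A$, and a word $w$, one can decide in polynomial time whether $g^t(w)=h^t(w)$ for all $t\geq 0$. The same holds for endomorphisms of the free group over $A$.
\end{corollary}

\begin{proof}
    Introduce a variable $Y_{a,t}$ for each $a\in A$ and $0\leq t\leq 2n$, with the rules
    \begin{equation*}
        Y_{a,0}\to a,\qquad Y_{a,t+1}\to Y_{b_1,t}\cdots Y_{b_l,t}\quad\text{where } g(a)=b_1\cdots b_l.
    \end{equation*}
    Then $Y_{a,t}$ generates $g^t(a)$. This yields programs of polynomial size for the words $g^t(w)$ with $t\leq 2n$, and likewise for $h$. By Theorem~\ref{t:2n}, it remains to run Plandowski's algorithm $2n$ times.

    For free groups, add variables for the inverse letters, and embed $F$ in the free group over $\{x,y\}$ by sending the $i$th letter to $y^ixy^{-i}$. By Theorem~\ref{t:main}, it suffices to apply Lohrey's algorithm to $g^t(w)h^t(w)^{-1}$ for $t\leq 2n$.
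\end{proof}

\subsection{Examples}
\label{ss:examples}

We end by testing the bound $n+r-s$. Note that $r=n$ whenever $M_g$ is non-singular, since a subgroup containing $g^t(A)$ then maps onto a lattice of rank $n$ in $\zz^A$. The first example is classical and is usually attributed to Nielsen (see \cite{Rozenberg1980,Karhumaki1981}).

\begin{example}\label{e:nielsen}
    Consider the binary substitutions
    \begin{equation*}
        g\from\left\{\begin{array}{lll}
            a & \mapsto & abb\\
            b & \mapsto & aabba,
        \end{array}\right.\qquad
        h\from\left\{\begin{array}{lll}
            a & \mapsto & abbaabb\\
            b & \mapsto & a,
        \end{array}\right.
    \end{equation*}
    and let $w=ab$. Both send $ab$ to $abbaabba$ and $ba$ to $aabbaabb$. Hence they agree on $w$ and on $g(w)=ab\,ba\,ab\,ba$. The word $g^2(w)$ starts with $g(w)aa$, and $g(aa)$ and $h(aa)$ differ in their fifth letter. So the two sequences first differ at $t=3$. Here $r=2$ and $s=1$, so $n+r-s=3$.

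    This example can be slowed down. Take letters $a_i$ and $b_i$ for $1\leq i\leq q$, so that $n=2q$. Let both substitutions raise the index by one when $i<q$. Let them act on $a_q$ and $b_q$ as $g$ and $h$ act on $a$ and $b$, with the images written in the letters $a_1$ and $b_1$. The sequences starting at $a_1b_1$ first differ at $t=3q$. Now $r=2q$ and $s=q$, so the bound of Theorem~\ref{t:main} is again attained.
\end{example}

In free groups, the value $2n-1$ is attained in every rank, even by automorphisms. For $n=1$, take the identity and the inversion. The next example covers the other ranks.

\begin{example}\label{e:sharp}
    Let $q=n-1\geq 1$ and let $F$ have basis $a,x_1,\dots,x_q$. Put $x_0=1$ and $x_{q+1}=x_1^2$, and define
    \begin{equation*}
        g(a)=x_1ax_1^{-1},\qquad g(x_i)=x_{i+1}x_1^{-1}\quad(1\leq i\leq q).
    \end{equation*}
    Since $g(x_q)=x_1$, the map $g$ is surjective, hence an automorphism. Let $\tau$ be the automorphism which sends $x_q$ to $x_qa$ and fixes the other basis elements, and let $h=g\tau$. Then $g$ and $h$ agree exactly on $\fix(\tau)$.

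    We have $g^t(a)=c_tac_t^{-1}$, where $c_0=1$ and $c_{t+1}=g(c_t)x_1$. By induction,
    \begin{equation*}
        c_i=x_i,\qquad c_{q+i}=x_ix_{i-1}^{-1}x_i\qquad(1\leq i\leq q).
    \end{equation*}
    The element $cac^{-1}$ is fixed by $\tau$ if and only if $c^{-1}\tau(c)\in\langle a\rangle$. This holds for $c=c_q$. It also holds for the other $c_t$ with $t<2q$, which do not involve $x_q$. It fails for $c_{2q}$, since
    \begin{equation*}
        c_{2q}^{-1}\tau(c_{2q})=x_q^{-1}x_{q-1}ax_{q-1}^{-1}x_qa.
    \end{equation*}
    Thus the orbits of $a$ under $g$ and $h$ first differ at $t=2q+1=2n-1$. As $r=n$ and $s=1$, this equals $n+r-s$.
\end{example}

The last example shows that Theorem~\ref{t:2n} does not extend to morphic images of D0L sequences.

\begin{example}\label{e:coding}
    Take letters $x_i$ for $i\in\zz/q\zz$ and $y_j$ for $j\in\zz/(q+1)\zz$, so that $n=2q+1$. Let $g$ add one to every index, and let $f$ erase all letters except $x_0$ and $y_0$, which it fixes. The words $f(g^t(x_1y_1))$ and $f(g^t(y_1x_1))$ differ exactly when $q(q+1)$ divides $t+1$. The first difference therefore appears after a number of steps which is quadratic in $n$.
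\end{example}

For free monoids, let $N(n)$ be the least integer that can replace $2n-1$ in Theorem~\ref{t:2n}. That theorem and Example~\ref{e:nielsen} give $3\lfloor n/2\rfloor\leq N(n)\leq 2n-1$. The automorphisms of Example~\ref{e:sharp} are not substitutions, so they do not close this gap.

\begin{question}
    What is the exact value of $N(n)$ for $n\geq 3$?
\end{question}

\begin{thebibliography}{10}

\bibitem{Antolin2022}
Y.~Antol\'in and A.~Jaikin-Zapirain.
\newblock The {H}anna {N}eumann conjecture for surface groups.
\newblock {\em Compos. Math.}, 158:1850--1877, 2022.

\bibitem{Bestvina1992}
M.~Bestvina and M.~Handel.
\newblock Train tracks and automorphisms of free groups.
\newblock {\em Ann. of Math.}, 135:1--51, 1992.

\bibitem{Culik1977}
K.~Culik~II and I.~Fri\v{s}.
\newblock The decidability of the equivalence problem for {D0L}-systems.
\newblock {\em Inform. and Control}, 35:20--39, 1977.

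\bibitem{Dicks1996}
W.~Dicks and E.~Ventura.
\newblock {\em The Group Fixed by a Family of Injective Endomorphisms of a Free Group}, volume 195 of {\em Contemp. Math.}
\newblock American Mathematical Society, 1996.

\bibitem{Ehrenfeucht1978}
A.~Ehrenfeucht and G.~Rozenberg.
\newblock Elementary homomorphisms and a solution of the {D0L} sequence equivalence problem.
\newblock {\em Theoret. Comput. Sci.}, 7:169--183, 1978.

\bibitem{Ehrenfeucht1980}
A.~Ehrenfeucht and G.~Rozenberg.
\newblock On a bound for the {D0L} sequence equivalence problem.
\newblock {\em Theoret. Comput. Sci.}, 12:339--342, 1980.

\bibitem{GouletOuellet2022}
H.~Goulet-Ouellet.
\newblock Pronilpotent quotients associated with primitive substitutions.
\newblock arXiv preprint, 2022.

\bibitem{Honkala2001}
J.~Honkala.
\newblock A polynomial bound for certain cases of the {D0L} sequence equivalence problem.
\newblock {\em Theory Comput. Syst.}, 34:263--272, 2001.

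\bibitem{Honkala2007}
J.~Honkala.
\newblock A new bound for the {D0L} sequence equivalence problem.
\newblock {\em Acta Inform.}, 43:419--429, 2007.

\bibitem{Jaikin2024}
A.~Jaikin-Zapirain.
\newblock Free groups are {$L^2$}-subgroup rigid.
\newblock arXiv:2403.09515, 2024.

\bibitem{Karhumaki1981}
J.~Karhum\"aki.
\newblock On the equivalence problem for binary {D0L} systems.
\newblock {\em Inform. and Control}, 50:276--284, 1981.

\bibitem{Linnell1993}
P.~A. Linnell.
\newblock Division rings and group von {N}eumann algebras.
\newblock {\em Forum Math.}, 5:561--576, 1993.

\bibitem{Logan2022}
A.~D. Logan.
\newblock The equalizer conjecture for the free group of rank two.
\newblock {\em Q. J. Math.}, 73:777--793, 2022.

\bibitem{Lohrey2006}
M.~Lohrey.
\newblock Word problems and membership problems on compressed words.
\newblock {\em SIAM J. Comput.}, 35:1210--1240, 2006.

\bibitem{Plandowski1994}
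W.~Plandowski.
\newblock Testing equivalence of morphisms on context-free languages.
\newblock In {\em Algorithms -- ESA '94}, volume 855 of {\em Lecture Notes in Comput. Sci.}, pages 460--470. Springer, 1994.

\bibitem{Ribes2010}
L.~Ribes and P.~Zalesskii.
\newblock {\em Profinite Groups}.
\newblock Springer, second edition, 2010.

\bibitem{Rozenberg1980}
G.~Rozenberg and A.~Salomaa.
\newblock {\em The Mathematical Theory of L Systems}.
\newblock Academic Press, 1980.

\bibitem{Ruohonen2005}
K.~Ruohonen.
\newblock Explicit test sets for iterated morphisms in free monoids and metabelian groups.
\newblock {\em Theoret. Comput. Sci.}, 330:171--191, 2005.

\bibitem{Ruohonen2008}
K.~Ruohonen.
\newblock {D0L} sequence equivalence is in {P} for fixed alphabets.
\newblock {\em RAIRO Theor. Inform. Appl.}, 42:361--374, 2008.

\bibitem{Salomaa1978}
A.~Salomaa.
\newblock {D0L} equivalence: the problem of iterated morphisms.
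\newblock {\em Bull. EATCS}, 4:5--12, 1978.

\bibitem{Takahasi1951}
M.~Takahasi.
\newblock Note on chain conditions in free groups.
\newblock {\em Osaka Math. J.}, 3:221--225, 1951.

\end{thebibliography}

\end{document}
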